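# A Descent Principle for Cohomological Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a torsion free group of type $FP_\infty$ which is finite dimensional in the large scale has finite cohomological dimension. Consequently type $FP$ and Poincaré duality are quasi-isometry invariants of torsion free groups. We then show that a group of type $FP_\infty$ has a finite dimensional classifying space for proper actions exactly when its Gorenstein dimension is finite. We deduce that the fundamental group of a finite aspherical complex has finitely generated center.

## §1 Introduction

The coarse approach to the Novikov conjecture first proves something about the metric space underlying a group $\Gamma$ and then descends to the group. The descent is an induction over the cells of $B\Gamma$, and it has to stop. This is why two hypotheses stand side by side in the integral theorem of Dranishnikov, Ferry and Weinberger [DFW]: the asymptotic dimension of $\Gamma$ is finite, and so is the complex $B\Gamma$. The first depends only on the metric. So does the property of having finitely many cells in each dimension [A]. What has not been known is whether the metric can force $B\Gamma$ to be finite dimensional.

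It does determine the dimension once that is known to be finite. This was proved by Gersten [Ge] for finite complexes and by Sauer [Sa] in general; see also [Li, M]. The inequality $\operatorname{cd}\Gamma\le\operatorname{asdim}\Gamma$ is available under the same kind of assumption [D]. For amenable groups and rational coefficients the assumption can be dropped [Sh, Sa]. The difficulty is that a nontrivial finite group is coarsely a point and has infinite cohomological dimension. One has to exclude torsion free groups which imitate this behavior. Kropholler's theory [K, CK, KM] does so for groups built from finite groups by iterated actions on finite dimensional contractible complexes.

Our purpose is to do so without any such action. Recall that $\Gamma$ has type $FP_n$ if $\mathbb Z$ has a projective resolution which is finitely generated through degree $n$. It has type $FP$ if it has type $FP_\infty$ and $\operatorname{cd}\Gamma<\infty$.

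**Theorem 1.** *Let $\Gamma$ be a torsion free group of type $FP_\infty$. If $\operatorname{asdim}\Gamma\le n$, or if $\Gamma$ coarsely embeds in a group of cohomological dimension $n$, then $\operatorname{cd}\Gamma\le n$.*

*Among finitely generated torsion free groups, each of the following is a quasi-isometry invariant: having type $FP$, having a finitely dominated classifying space, and being a Poincaré duality group of dimension $n$.*

When there is torsion, the right object is the classifying space $\underline E\Gamma$ for proper actions. Bahlekeh, Dembegioti and Talelli [BDT], following [T], conjectured that it has a finite dimensional model if and only if the Gorenstein cohomological dimension of $\Gamma$ is finite. We prove this for all groups of type $FP_\infty$. The coarse dimension in the next statement is defined in §2. It is at most the asymptotic dimension and is monotone under coarse embeddings.

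**Theorem 2.** *For a group $\Gamma$ of type $FP_\infty$ the following are equivalent:*

1. *$\underline E\Gamma$ has a finite dimensional model;*
2. *$\Gamma$ has finite Gorenstein cohomological dimension;*
3. *$\Gamma$ has finite coarse dimension.*

There are two applications to aspherical spaces. The first says that finite dimensionality is redundant in the usual criterion for Poincaré duality. For $n=1$ this is the classical description of groups with two ends, and for $n=2$ it follows from Bowditch's theorem on planar groups [Bo].

**Theorem 3.** *Let $\Gamma$ be a torsion free group of type $FP_n$. If $H^i(\Gamma;\mathbb Z\Gamma)=0$ for $i<n$ and $H^n(\Gamma;\mathbb Z\Gamma)$ is infinite cyclic, then $\Gamma$ is a Poincaré duality group of dimension $n$.*

**Theorem 4.** *Let $\Gamma$ have type $FP$. If $N$ is a normal subgroup with $H_*(N;\mathbb Z)$ finitely generated, then $\Gamma/N$ has type $FP_\infty$ and $\underline E(\Gamma/N)$ has a finite dimensional model. The center of $\Gamma$ is finitely generated.*

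As far as we know, the last assertion was open even for closed aspherical manifolds, where it arises in the study of torus actions and of bundles (see [CWY, HLLR]).

We do not remove the finite type hypotheses. Some hypothesis is needed for the inequality in Theorem 1, since $\mathbb Q$ has asymptotic dimension 1 and cohomological dimension 2. Nor do we address Wall's finiteness obstruction, which separates finitely dominated complexes from finite ones.

To see what is behind these results, consider the group $\{1,t\}$ of order two. Its mod 2 homology is carried by the bar cycles $[t|t|\cdots|t]$, so a single letter produces essential cycles in every degree. We will find that any counterexample to Theorem 1 has essential cycles of arbitrarily high degree written in a fixed finite alphabet. Our main technical result is that only torsion can cause this.

**Theorem 5.** *For every $m$ there is a $j_0$ with the following property. Let $\Gamma$ be a group and $U$ a $\Gamma$-module with $H_i(H;U)=0$ for all $i>0$ and all finite subgroups $H$. If $j\ge j_0$, then every cycle $\sum u\,[g_1|\cdots|g_j]$ with coefficients in $U$, whose entries all lie in one set of $m$ elements, is a boundary.*

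Several ingredients are borrowed. We associate the idea that such cycles should be negligible with the recent proof of the Bass trace conjecture [O], where the coefficients are complex numbers. Dimension shifting by a module of functions on $\Gamma$ comes from [Be, CK]. The bound on torsion is Kropholler's argument [K], and the treatment of normalizers is modeled on Brown's use of Smith theory [Br1]. In §3 we use exponential weights as in [BCG], randomized rounding [RT], and partitions by exponential clocks as in [MPX]. The passage from an entropy bound to a dimension bound is in the spirit of [LW]. The additional step is to make the partition equivariant, which we do by using the approximate symmetries of a path as part of its label.

Section 2 contains the descent argument, which derives Theorem 1 from Theorem 5. Section 3 proves Theorem 5 and is independent of the rest. Section 4 deals with torsion, and the last section with the applications.

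## §2 Coarse dimension and descent

Groups are countable and carry proper left invariant metrics. The ring $R$ is $\mathbb Z$ or a field. Tensor products are taken over the ground ring, with the diagonal action.

Let $C_*$ be the homogeneous bar resolution of $\mathbb Z$, with basis the tuples $(g_0,\dots,g_j)$. The *letters* of a tuple are the elements $g_{i-1}^{-1}g_i$, which are its entries in bar notation. Let $C_*(r)$ be spanned by the tuples of diameter at most $r$.

DEFINITION. The *coarse dimension* $\operatorname{cdim}\Gamma$ is at most $n$ if for every $r$ there is an augmentation preserving chain map $f:C_*(r)\to C_*$ which vanishes above degree $n$ and has the following property: all vertices of $f(g_0,\dots,g_j)$ lie within a uniformly bounded distance of $g_0$. We do not ask that $f$ be equivariant.

A closely related invariant is studied in [M].

**Lemma 2.1.** *We have $\operatorname{cdim}\Gamma\le n$ in each of the following cases.*

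(a) *$\operatorname{asdim}\Gamma\le n$.*

(b) *$\Gamma$ acts with finite stabilizers on a contractible $n$-dimensional simplicial complex.*

(c) *There are a bounded complex $D$ of projective $\mathbb Z\Gamma$-modules, zero above degree $n$, an equivariant chain map $u:C_*\to D$, and an additive chain map $\varepsilon:D\to\mathbb Z$ such that $\varepsilon u$ is the augmentation. This holds in particular if $\operatorname{cd}\Gamma\le n$.*

(d) *$\Gamma$ coarsely embeds in a group $\Lambda$ with $\operatorname{cdim}\Lambda\le n$.*

*Proof.* (a) Take a uniformly bounded cover whose $r$-neighborhoods have multiplicity at most $n+1$. Sending each group element to a member containing it maps $C_*(r)$ to the oriented chain complex of the nerve of the neighborhoods. Order the members and choose a point in each. This gives a chain map back to $C_*$, and the composite is the required $f$.

(b) Call the complex $X$. Since $C_*$ is free and $X$ is acyclic, there is an equivariant augmentation preserving chain map $C_*\to C_*(X)$. For each vertex $v$ choose $g_v$ so that $g_v^{-1}v$ is a fixed representative of the orbit of $v$. With an ordering of the vertices, this gives a chain map $C_*(X)\to C_*$. The composite has the required bound, because $C_*(r)$ has finitely many orbits of tuples in each degree and the stabilizers are finite.

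(c) The augmentation $C_*\otimes D\to D$ is a surjective quasi-isomorphism, so it has an equivariant chain section $v$. Put $f=(1\otimes\varepsilon)vu$. This preserves the augmentation and vanishes above degree $n$. The bound holds on $C_*(r)$ because $vu$ is equivariant.

(d) Apply the embedding, then a map $f$ for $\Lambda$, and then a map $\Lambda\to\Gamma$ sending each point to an element whose image is nearest to it. ∎

An $R$-linear map between finitely generated based free $R\Gamma$-modules is *bounded* if there is a finite set $S\subset\Gamma$ such that the image of each $R$-basis element $ge_i$ is supported in $gS$.

DEFINITION. An $R\Gamma$-module $M$ is *coarsely projective* if there are an epimorphism $\pi:F\to M$ from a finitely generated free module and an $R$-linear section $s$ such that $s\pi$ is bounded.

Such a module is free over $R$.

**Lemma 2.2.** (a) *A coarsely projective module has type $FP_\infty$.*

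(b) *Let $P_*$ be a resolution of $R$ by finitely generated free $R\Gamma$-modules. If $\operatorname{cdim}\Gamma\le n$, then $M=P_n/dP_{n+1}$ is coarsely projective.*

*Proof.* (a) The kernel $K$ of $\pi$ is the image of the bounded map $1-s\pi$. So it is generated by its elements supported in one finite set. These form a finitely generated $R$-module, and generators for it give an epimorphism $F'\to K$ with $F'$ finitely generated and free. The map $1-s\pi$ lifts to a bounded map $F\to F'$, which restricts to a section on $K$. Thus $K$ is coarsely projective, and we may repeat.

(b) Choose equivariant maps of resolutions $u:P_*\to C_*\otimes R$ and $v:C_*\otimes R\to P_*$. Through degree $n+1$ the image of $u$ lies in some $C_*(r)\otimes R$. In these degrees $\varphi=vfu$ is a bounded augmentation preserving chain map, and $\varphi_{n+1}=0$.

The reduced cycles of $P_j$ supported in a given ball form a finitely generated $R$-module, so they all bound in one larger ball. Using translations, we obtain by induction bounded maps $h_j:P_j\to P_{j+1}$ with $1-\varphi=dh+hd$ through degree $n$. Now $1-dh_n=\varphi_n+h_{n-1}d$ is bounded, vanishes on $dP_{n+1}$, and induces the identity of $M$. It defines the section. ∎

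Call a module *admissible* if its restriction to each finite subgroup is a summand of a module induced from the trivial group. The tensor product of an admissible module with any module is admissible. Admissible modules satisfy the hypothesis of Theorem 5.

**Theorem 2.3.** *Let $M$ be coarsely projective. If $M\otimes N$ is admissible, then $H_j(\Gamma;M\otimes N)=0$ for all $j>0$. If $M$ is projective over every finite subgroup, then $M$ is projective.*

*Proof.* Let $A$ be the module of all functions $\Gamma\to R$, and let $\bar A$ be its quotient by the constants. The sequence $0\to R\to A\to\bar A\to0$ splits over $R$. Write $m_i=\pi(e_i)$, and let $S$ be a finite set bounding $s\pi$.

For $y\in M$, the function $b\mapsto b\,s(b^{-1}y)$ takes its values in a finitely generated $R$-submodule of $F$. It is therefore an element $\hat s(y)$ of $F\otimes A$. The map $\hat s$ is equivariant and $(\pi\otimes1)\hat s(y)=y\otimes1$. Composing with $ge_i\mapsto g\otimes gm_i$ gives an equivariant map
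$$\Phi:M\to R\Gamma\otimes M\otimes A,\qquad \Phi(m_i)=\sum_{g\in S}\sum_l g\otimes gm_l\otimes\alpha_{igl}.$$
The augmentation of the first factor carries $\Phi(y)$ to $y\otimes 1$.

We use $\Phi$ to take cones. If $\Phi(y)=\sum g\otimes y'\otimes\alpha$, put
$$T\big((g_0,\dots,g_j)\otimes y\otimes u\big)=\sum(g,g_0,\dots,g_j)\otimes y'\otimes\alpha\otimes u .$$
This is equivariant, so it defines a map $C_j(\Gamma;M\otimes N)\to C_{j+1}(\Gamma;M\otimes A\otimes N)$. In positive degrees $\partial T+T\partial$ is induced by the inclusion of the constants.

Let $z$ be a cycle of degree $j>0$. Then $Tz$ reduces to a cycle $z_1$ with coefficients in $M\otimes\bar A\otimes N$, and the connecting homomorphism takes $[z_1]$ to $[z]$. Repeat with $\bar A\otimes N$ in place of $N$. We obtain cycles
$$z_k\in C_{j+k}(\Gamma;M\otimes\bar A^{\otimes k}\otimes N)$$
whose classes all map to $[z]$.

Every value of $T$ is a sum of terms of the form $(g_0,g_1,\dots)\otimes g_0m_l\otimes u$. On such a term $T$ adds a vertex in $g_0S$, and hence a letter in $S^{-1}$. So the letters of all the $z_k$ lie in one finite set. Their coefficient modules are admissible. By Theorem 5, $[z_k]=0$ for large $k$, and therefore $[z]=0$.

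Suppose now that $M$ is projective over the finite subgroups. Then $\operatorname{Tor}^{R\Gamma}_1(N,M)=H_1(\Gamma;M\otimes N)=0$ for every $N$. So $M$ is flat. It is finitely presented by Lemma 2.2, and hence projective. ∎

**Corollary 2.4.** *Let $\Gamma$ have type $FP_\infty$ over $R$, with $\operatorname{cdim}\Gamma\le n$. Then $H_j(\Gamma;N)=0$ for $j>n$ and every admissible $R\Gamma$-module $N$. If $\Gamma$ is torsion free, or if $R=\mathbb Q$, then $\operatorname{cd}_R\Gamma\le n$.*

*Proof.* Take $M$ from Lemma 2.2(b). For $j>n$ we have $H_j(\Gamma;N)=H_{j-n}(\Gamma;M\otimes N)$. Both assertions now follow from Theorem 2.3. ∎

*Proof of Theorem 1.* The inequality follows from Lemma 2.1 and Corollary 2.4. Type $FP_\infty$ and finite presentability are quasi-isometry invariants [A]. So a torsion free group quasi-isometric to a group of type $FP$ has type $FP$.

The space $B\Gamma$ is finitely dominated exactly when $\Gamma$ is finitely presented and of type $FP$. A group of type $FP$ is a Poincaré duality group of dimension $n$ exactly when $H^*(\Gamma;\mathbb Z\Gamma)$ is a single copy of $\mathbb Z$ in degree $n$. For both facts see [Br1, Ch. VIII]. The graded abelian group $H^*(\Gamma;\mathbb Z\Gamma)$ is a quasi-isometry invariant [Ge, Li]. ∎

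We also obtain Moore's conjecture (see [ACGK]) for finitely generated modules over these rings.

**Corollary 2.5.** *Let $H\subset\Gamma$ be a subgroup of finite index containing all elements of prime order. A finitely generated $R\Gamma$-module which is projective over $RH$ is projective.*

*Proof.* An $H$-equivariant section is bounded, so the module is coarsely projective. Every elementary abelian subgroup lies in $H$. By Chouinard's theorem [C], the module is therefore projective over every finite subgroup. Apply Theorem 2.3. ∎

## §3 Compressing the complex of short simplices

Let $\Gamma$ have a symmetric generating set with at most $m$ elements, $m\ge1$, and let $d$ be the word metric. Let $E(L)$ be the realization of the simplicial set of tuples $(g_0,\dots,g_j)$ with $\sum d(g_{i-1},g_i)\le L$. This is a free cocompact $\Gamma$-complex of dimension at most $L$.

**Theorem 3.1.** *Given $m$ and $\delta>0$, there are $D$ and $L_0$, independent of $\Gamma$, such that the following holds for every integer $L\ge L_0$. There is an equivariant map from $E(L)$ to a simplicial $\Gamma$-complex of dimension less than $2\delta L$, in which every simplex stabilizer is virtually $\mathbb Z^k$ with $k\le D$.*

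The vertices of the target will be called labels. At each point of $E(L)$ the labels compete, with randomly chosen handicaps. We will show that the handicaps can be chosen so that no point has $2\delta L$ winners.

Constants are chosen in the following order. Put
$$B=4m^2,\qquad h=\log\big(65(m+1)\big),\qquad c=\frac1{32B^4}.$$
Choose $\eta>0$, and then an integer $r$, so that
$$(6\eta/\delta)^\delta\le e^{-3h},\qquad 8B^4\,\frac{3h}{c}\,r^{-1/2}\le\frac\eta2 .$$
Lemma 3.2 below supplies $\kappa>0$ depending only on $m$ and $r$. Choose $\epsilon>0$ with
$$2\epsilon(B^2/\kappa)^4\le c .$$
Finally, $L$ is large in terms of all of these, and $n=\lfloor L/r\rfloor$.

A point of $E(L)$ with vertices $g_0,\dots,g_j$ and barycentric coordinates $t_0,\dots,t_j$ determines, almost everywhere, a step function $\gamma:[0,1]\to\Gamma$. It takes the values $g_i$ on consecutive intervals of lengths $t_i$. We use $\gamma$ to denote the point as well. Divide $[0,1]$ into equal intervals $J_1,\dots,J_n$. For $a\in\Gamma$ define
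$$\rho_s(a)=n\int_{J_s}d(a,\gamma(t))\,dt,\qquad p_s(a)=\frac{(2m)^{-\rho_s(a)}}{\sum_{a'}(2m)^{-\rho_s(a')}} .$$
The sum converges, because a sphere of radius $t$ has at most $m^t$ points. The probability measures $p_s$ depend equivariantly on $\gamma$, and continuously in the $\ell^1$ norm.

**Lemma 3.2.** *There is a $\Gamma$-set of "codes" with at most $(64(m+1))^L$ orbits, and there are probability measures $p^x_1,\dots,p^x_n$ depending equivariantly on the code $x$, with the following property. Each $\gamma$ has a random code $x$, its "rounding", such that for all $s$ and $a$*
$$B^{-1}p_s(a)\le p^x_s(a)\le Bp_s(a)\quad\text{always},\tag{1}$$
$$\mathbb E\,|p_s^x(a)-p_s(a)|\le 2Br^{-1/2}p_s(a).\tag{2}$$
*Moreover there is $\kappa=\kappa(m,r)>0$ such that for every $\gamma$*
$$\frac1n\sum_s\sum_a\big(B^{-2}p_s(a)-\kappa\big)_+\ge\frac1{4B^2}.\tag{3}$$

*Proof.* Join consecutive vertices by geodesics, and add stationary steps. This describes $\gamma$ by a walk $w_0,\dots,w_L$ with $d(w_{i-1},w_i)\le1$, and by jump times $0\le\tau_1\le\dots\le\tau_L\le1$.

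Split the indices into consecutive blocks $I_s$, with $\tau_i\in J_s$ for $i\in I_s$. Let $v_s=|I_s|$, and let $w(s)$ be the position before the jumps in $I_s$. For $i\in I_s$, let $u_i$ be the fraction of $J_s$ lying after $\tau_i$. Then
$$\rho_s(a)=d(a,w(s))+\sum_{i\in I_s}u_i\big(d(a,w_i)-d(a,w_{i-1})\big).\tag{4}$$

Round each $u_i$, $i\in I_s$, to one of the two adjacent multiples of $1/(v_s+r)$. Do this independently for the different $i$, and so that the expected value is $u_i$. The code $x$ consists of the walk, the blocks, and the rounded values. Define $\rho^x_s$ by (4) with the rounded values, and define $p^x_s$ from $\rho^x_s$ as before.

We count codes with $w_0=1$. There are at most $(m+1)^L$ walks and $4^L$ choices of blocks. The $u_i$ are monotone within a block. So the number of possibilities for their downward roundings is at most
$$\prod_s\binom{2v_s+r}{v_s}\le2^{2L+nr}\le8^L.$$
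There are $2^L$ ways to decide which values are rounded upward instead. This gives the stated bound.

The difference $\rho^x_s(a)-\rho_s(a)$ is a sum of $v_s$ independent terms of mean zero, each of size at most $1/(v_s+r)$. Its absolute value is thus at most $1$, and has expectation at most $r^{-1/2}$. Put
$$Y_a=(2m)^{\rho_s(a)-\rho^x_s(a)},\qquad \bar Y=\sum_ap_s(a)Y_a.$$
Both lie in $[1/(2m),2m]$, and each differs from $1$ by at most $2mr^{-1/2}$ in expected absolute value. Since $p^x_s(a)/p_s(a)=Y_a/\bar Y$, we get (1) and (2).

At least half of the blocks have $v_s\le4r$. For these, (4) gives
$$p_s(a)\le(2m)^{8r-d(a,w(s))}.$$
So $p_s$ gives mass at least $3/4$ to a set of at most $K$ points, where $K$ depends only on $m$ and $r$. Taking $\kappa=1/(4KB^2)$ gives (3). ∎

We next record the approximate symmetries of $\gamma$. Define
$$\theta(g)=\frac1n\sum_s\sum_ap_s(a)\,p_s(ga).$$
This is a probability measure on $\Gamma$. Translating $\gamma$ conjugates $\theta$.

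For $\sigma\subset\Gamma$ with $|\sigma|\le1/\epsilon$, let $c_\sigma$ be the proportion of those $\tau\in[\epsilon,2\epsilon]$ for which $\sigma=\{g:\theta(g)>\tau\}$. Then $\sum_\sigma c_\sigma=1$. The function $c_\sigma$ is continuous in $\gamma$, since the condition on $\tau$ reads $\max_{g\notin\sigma}\theta(g)\le\tau<\min_{g\in\sigma}\theta(g)$.

Call $\sigma$ *active* if $c_\sigma>0$. The active sets at a point are nested. Hence there are at most $1+1/\epsilon$ of them, and no two are conjugate.

Let $\Gamma_\sigma$ be the stabilizer of the set $\sigma$ under conjugation, and put
$$N_\sigma=\langle\sigma\cap\Gamma_\sigma\rangle .$$
This is a normal subgroup of $\Gamma_\sigma$ with at most $1/\epsilon$ generators. Its center has finite index, because $\Gamma_\sigma$ permutes the finite set $\sigma$. By Schur's theorem its commutator subgroup is finite. So $N_\sigma$ is virtually $\mathbb Z^k$ with $k\le1/\epsilon$. If $\sigma$ is active, then
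$$\theta(g)\le2\epsilon\qquad\text{for all }g\in\Gamma_\sigma\setminus N_\sigma,\tag{5}$$
because such a $g$ does not belong to $\sigma$.

A *pattern* is a quadruple $y=(s,a,s',a')$ with $1\le s,s'\le n$ and $a,a'\in\Gamma$. The group acts freely on patterns by $gy=(s,ga,s',ga')$. A *label* is a pair $\ell=(\sigma,N_\sigma y)$. The group acts on labels, by conjugation on the first entry, and the stabilizer of $\ell$ is $N_\sigma$. Write
$$O_\ell=N_\sigma y,\qquad O'_\ell=\Gamma_\sigma y\setminus N_\sigma y .$$

A point $\gamma$ defines two measures on patterns,
$$\bar P(y)=n^{-2}p_s(a)p_{s'}(a'),\qquad P(y)=n^{-2}(p_s(a)-\kappa)_+(p_{s'}(a')-\kappa)_+ ,$$
and a function on labels,
$$Q(\ell)=\big(P(O_\ell)-P(O'_\ell)\big)_+ .$$
The measure $\bar P$ is a probability measure, and $P\le\bar P$ has finite support. At most one $N_\sigma$-orbit in $\Gamma_\sigma y$ can carry more than half of the $P$-mass of $\Gamma_\sigma y$. Since distinct active sets are not conjugate, we conclude:

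(∗) *At each point $\gamma$, every $\Gamma$-orbit of labels contains at most one label with $c_\sigma Q(\ell)>0$.*

For a code $x$, define $\theta^x,\bar P^x,P^x,Q^x$ by using $p^x$ in place of $p$. Define $P^x_\pm$ by using $B^{\pm1}p^x$ in the formula for $P$, and put
$$Q^x_-(\ell)=\big(P^x_-(O_\ell)-P^x_+(O'_\ell)\big)_+ .$$

**Lemma 3.3.** *If $x$ is a rounding of $\gamma$, then $Q^x_-\le Q$. For each active $\sigma$, the sum of $Q^x_-(\ell)$ over the labels with first entry $\sigma$ is at least $c$.*

*Proof.* By (1) we have $P^x_-\le P\le P^x_+$, which gives the first assertion. By (1) and (3), the total mass of $P^x_-$ is at least $(4B^2)^{-2}=2c$.

Call a pattern $y$ with $P^x_-(y)>0$ *bad* if $P^x_+(gy)>0$ for some $g\in\Gamma_\sigma\setminus N_\sigma$. In that case the four numbers $p_s(a)$, $p_s(ga)$, $p_{s'}(a')$, $p_{s'}(ga')$ all exceed $\kappa/B^2$. For fixed $g$, the sum of their product over all patterns is $n^2\theta(g)^2$. Each pattern has $P^x_-$-mass at most $n^{-2}$. So by (5) the bad patterns have total mass at most
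$$(B^2/\kappa)^4\sum_{g\in\Gamma_\sigma\setminus N_\sigma}\theta(g)^2\le2\epsilon(B^2/\kappa)^4\le c .$$
If $O_\ell$ contains a pattern of positive mass which is not bad, then $P^x_+(O'_\ell)=0$, and $Q^x_-(\ell)=P^x_-(O_\ell)$. The second assertion follows. ∎

Let $\mathcal B$ be the countable set of $\Gamma$-orbits of labels. We define a finite family $\mathcal Q$ of summable functions on $\mathcal B$.

Take a code $x$ and let $T_x=\{g:\theta^x(g)>\epsilon/B^2\}$. This set has at most $B^2/\epsilon$ elements. Take integers $0\le k_\sigma\le L^2$ which vanish unless $\sigma\subset T_x$. For each such choice, $\mathcal Q$ contains the three functions
$$q^{x,k}(b)=\sum_{\ell\in b}k_\sigma Q^x(\ell),\qquad q_-^{x,k}(b)=\sum_{\ell\in b}k_\sigma Q_-^x(\ell),\qquad \bar q^{x,k}(b)=\sum_{\ell\in b}k_\sigma\bar P^x(O_\ell),$$
where $\sigma$ is the first entry of $\ell$. Translating $(x,k)$ does not change these functions. Therefore, for large $L$,
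$$|\mathcal Q|\le3\,(64(m+1))^L\,(L^2+1)^{2^{B^2/\epsilon}}\le e^{hL}.$$
If $x$ is a rounding of $\gamma$, then by (1) every set active at $\gamma$ lies in $T_x$. We write $\|q\|=\sum_bq(b)$.

**Lemma 3.4.** *There are positive numbers $\xi_b$, $b\in\mathcal B$, such that for all $q,q'\in\mathcal Q$:*

(a) *if $\|q\|\ge2hL$, then $\xi_b<q(b)$ for some $b$;*

(b) *if $\|q'\|\le\eta L$, then fewer than $\delta L$ orbits $b$ satisfy $|\xi_b-q(b)|\le q'(b)$.*

*Proof.* Choose the $\xi_b$ independently, with the exponential distribution of mean one. For a given $q$, condition (a) fails with probability $e^{-\|q\|}\le e^{-2hL}$.

For given $q$ and $q'$, the events in (b) are independent, and their probabilities sum to at most $2\eta L$. Put $j=\lceil\delta L\rceil$. The probability that $j$ or more of them occur is at most
$$\frac{(2\eta L)^j}{j!}\le(6\eta/\delta)^{\delta L}\le e^{-3hL}.$$
Summing over $\mathcal Q$ and over $\mathcal Q\times\mathcal Q$, the total probability of failure is at most $2e^{-hL}<1$. ∎

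Fix such numbers. The *score* at $\gamma$ of a label $\ell$ in the orbit $b$ is
$$f_\ell(\gamma)=c_\sigma Q(\ell)/\xi_b .$$
The scores are continuous and equivariant. Only finitely many are nonzero near any point, and by Lemma 3.3 at least one is positive. A *winner* at $\gamma$ is a label of maximal score.

**Lemma 3.5.** *Every point has fewer than $2\delta L$ winners.*

*Proof.* Fix $\gamma$ and let $1/\lambda$ be the maximal score. Then
$$\xi_b\ge\lambda c_\sigma Q(\ell)\qquad\text{for all }\ell\in b,\tag{6}$$
with equality exactly for the winners.

We first show that $\lambda<3hL/c$. Suppose not. Take any rounding $x$, and put $k_\sigma=\lfloor3hLc_\sigma/c\rfloor$. By (6), (∗) and Lemma 3.3, we have $\xi_b\ge q_-^{x,k}(b)$ for every $b$. On the other hand
$$\|q^{x,k}_-\|\ge c\sum_\sigma k_\sigma\ge3hL-c(1+1/\epsilon)\ge2hL .$$
This contradicts Lemma 3.4(a).

Now put, for active $\sigma$,
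$$k_\sigma=\lfloor\lambda c_\sigma\rfloor,\qquad k'_\sigma=\big\lceil B^2(1+8B^2r^{-1/2}\lambda c_\sigma)\big\rceil ,$$
and let both vanish for all other $\sigma$. For every rounding $x$, the choice of $r$ gives
$$\|\bar q^{x,k'}\|=\sum_\sigma k'_\sigma\le(B^2+1)(1+1/\epsilon)+8B^4r^{-1/2}\lambda\le\eta L .$$

Let $x$ be the random rounding of $\gamma$. Let $\ell=(\sigma,N_\sigma y)$ be a winner, let $b$ be its orbit, and put $\Omega=\Gamma_\sigma y$. The labels contributing to $q^{x,k}(b)$ correspond to the $N_\sigma$-orbits in $\Omega$. At most one of them has $Q^x>0$. So $q^{x,k}(b)$ is $k_\sigma$ times the maximum of $Q^x$ over these labels. Likewise $Q(\ell)$ is the maximum of $Q$ over them. The two maxima differ by at most
$$\Delta=\sum_{y'\in\Omega}|P^x(y')-P(y')| .$$
Equality in (6) therefore gives
$$|\xi_b-q^{x,k}(b)|\le\bar P(\Omega)+\lambda c_\sigma\Delta .$$

By (1) and (2), we have $\mathbb E\Delta\le4B^2r^{-1/2}\bar P(\Omega)$. Also $\bar P(\Omega)\le B^2\bar P^x(\Omega)$ always. Markov's inequality now shows that, with probability at least $1/2$,
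$$|\xi_b-q^{x,k}(b)|\le(1+8B^2r^{-1/2}\lambda c_\sigma)\bar P(\Omega)\le\bar q^{x,k'}(b).$$

Hence there is one rounding for which this inequality holds for at least half of the winners. By (∗), distinct winners lie in distinct orbits. Lemma 3.4(b) finishes the proof. ∎

*Proof of Theorem 3.1.* Let $f=\max_\ell f_\ell$. Consider the ratio to $f$ of the $\lceil2\delta L\rceil$-th largest score. This is a continuous invariant function, and it is less than $1$ everywhere by Lemma 3.5. Since $E(L)/\Gamma$ is compact, it is bounded by some $t<1$.

Normalize the functions $(f_\ell-tf)_+$ to have sum one. They define an equivariant map to the simplicial complex whose simplices are the sets of fewer than $2\delta L$ labels. The stabilizer of a simplex has a subgroup of finite index contained in some $N_\sigma$. So we may take $D=1/\epsilon$. ∎

*Proof of Theorem 5.* We may replace $\Gamma$ by the subgroup generated by the entries of the cycle. This has a symmetric generating set of at most $2m$ elements, and the cycle is carried by $E(j)$.

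Apply Theorem 3.1 with $L=j$ and $\delta=1/4$. Let $Y$ be the barycentric subdivision of the target. In Borel equivariant homology, the map $H_j^\Gamma(E(j);U)\to H_j(\Gamma;U)$ factors through $H_j^\Gamma(Y;U)$.

Each cell stabilizer $V$ of $Y$ acts properly on a Euclidean space of dimension at most $D$. The spectral sequence of this action and the hypothesis on $U$ give $H_i(V;U)=0$ for $i>D$. The spectral sequence for $Y$ then gives $H^\Gamma_j(Y;U)=0$ as soon as $j>j/2+D$. ∎

## §4 Groups with torsion

We use the following criterion of Lück [Lü, Theorem 1.10], which refines [KM]. Suppose that the finite subgroups of $\Gamma$ have bounded order, and that there is a $d$ with this property:

> For every finite subgroup $H$, every integral module over the Weyl group $N_\Gamma(H)/H$ which is projective over the finite subgroups has projective dimension at most $d$.

Then $\underline E\Gamma$ has a finite dimensional model.

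The Weyl groups need not have type $FP_\infty$ over $\mathbb Z$, so we work one prime at a time.

**Lemma 4.1.** *If $\Gamma$ has type $FP_\infty$ and finite coarse dimension, then its finite subgroups have bounded order.*

*Proof.* Take $M$ from Lemma 2.2(b) with $R=\mathbb Z$. By Corollary 2.4, $M\otimes\mathbb Q$ is projective over $\mathbb Q\Gamma$. Clearing denominators, some positive multiple $e$ of the identity of $M$ factors through $P_n$. For finite $H$, the integer $e$ therefore annihilates the Tate group
$$\hat H^n(H;M)\cong\hat H^0(H;\mathbb Z)=\mathbb Z/|H|.$$
So $|H|$ divides $e$. ∎

**Lemma 4.2.** *Let $k=\mathbb F_p$. If $\Gamma$ has type $FP_\infty$ over $k$ and $\operatorname{cdim}\Gamma\le n$, then the same is true of $N_\Gamma(P)/P$ for every finite $p$-subgroup $P$.*

*Proof.* The bound on coarse dimension follows from Lemma 2.1(d). Type $FP_\infty$ is unaffected by finite index and by finite normal subgroups. So it suffices to prove that $N_\Gamma(P)$ has type $FP_\infty$ over $k$.

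Suppose first that $P=Z$ has order $p$, and put $N=N_\Gamma(Z)$. All products below are countably infinite. The set $\Gamma/Z$ is the disjoint union of the fixed sets of the conjugates of $Z$. Let $U=\prod k[\Gamma/Z]$. Let $U'$ consist of the sequences whose terms are all supported in one finite union of these fixed sets. Then
$$U'=\operatorname{Ind}_N^\Gamma\prod k[N/Z].$$

A finite subgroup $H$ contains only finitely many conjugates of $Z$, and it acts freely on the complement of their fixed sets. A fundamental domain for this free action exhibits $U/U'$ as an $H$-module induced from the trivial group. Thus $U/U'$ is admissible. The homology of $\Gamma$ commutes with products of $k\Gamma$-modules. So for $j>n$, Corollary 2.4 gives
$$H_j\Big(N;\prod k[N/Z]\Big)\cong H_j(\Gamma;U)\cong\prod H_j(Z;k).\tag{7}$$

Let $Y_t$ be the Rips complexes of $N/Z$. Their union is contractible. The group $N$ acts on each $Y_t$ cocompactly, with finite stabilizers, so $H^N_j(Y_t;-)$ commutes with products. Since $Z$ acts trivially on $Y_t$, the left side of (7) is
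$$\operatorname*{colim}_t\prod H_j(Y_t\times BZ;k).$$
The isomorphism (7) is induced by projection to $BZ$. All homology groups of $BZ$ with coefficients in $k$ are nonzero. The Künneth formula therefore gives $\operatorname{colim}_t\prod\tilde H_i(Y_t;k)=0$ for every $i$.

Apply this to a sequence enumerating the countable group $\tilde H_i(Y_t;k)$. We find that this group maps to zero in some $\tilde H_i(Y_{t'};k)$. By Brown's criterion [Br2, Theorem 2.2], $N$ has type $FP_\infty$ over $k$.

For general nontrivial $P$, choose a central subgroup $Z$ of order $p$. Apply induction on $|P|$ to the subgroup $P/Z$ of $N_\Gamma(Z)/Z$. It shows that $N_\Gamma(Z)\cap N_\Gamma(P)$ has type $FP_\infty$ over $k$. This intersection has finite index in $N_\Gamma(P)$. ∎

*Proof of Theorem 2.* We use two facts from [BDT]. Condition (1) implies (2). Condition (2) holds if and only if there is a $\mathbb Z$-split monomorphism of $\mathbb Z\Gamma$-modules $\mathbb Z\to A$, with $A$ free over $\mathbb Z$ and of finite projective dimension. Lemma 2.1(c), applied to a resolution of $A$, then shows that (2) implies (3).

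Assume that $\operatorname{cdim}\Gamma\le n$. Let $H$ be finite, and put $W=N_\Gamma(H)/H$. Let $k$ be a prime field and $V$ an admissible $kW$-module. We claim that
$$H_j(W;V)=0\qquad\text{for }j>n.\tag{8}$$

Let $P$ be a Sylow subgroup of $H$ for the characteristic of $k$, trivial if $k=\mathbb Q$. By the Frattini argument, $W$ is the quotient of a subgroup $W'\subset N_\Gamma(P)/P$ by a finite group whose order is invertible in $k$. Hence $H_*(W;V)=H_*(W';V)$, and $V$ is admissible over $W'$. The module induced from $V$ to $N_\Gamma(P)/P$ is admissible by the Mackey formula. Now (8) follows from Shapiro's lemma, Lemma 4.2 and Corollary 2.4. When $k=\mathbb Q$, Lemma 4.2 is not needed.

Let $U$ be a $\mathbb ZW$-module which is projective over the finite subgroups. By (8), the group
$$\operatorname{Tor}_j^{\mathbb ZW}(U',U)=H_j(W;U\otimes U')$$
vanishes for $j>n$ whenever $U'$ is a vector space over a prime field. By extensions and direct limits, the same holds whenever $U'$ is a torsion abelian group.

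For arbitrary $U'$, the map $U'\to U'\otimes\mathbb Q$ has torsion kernel and cokernel. So the Tor group vanishes for $j>n+1$. Flat modules over a countable ring have projective dimension at most one [Si]. Hence $U$ has projective dimension at most $n+2$. Together with Lemma 4.1, this verifies Lück's criterion. ∎

## §5 Duality, quotients and centers

*Proof of Theorem 3.* Let $P_*$ be a free resolution of $\mathbb Z$, finitely generated through degree $n$. Put $P^i=\operatorname{Hom}_\Gamma(P_i,\mathbb Z\Gamma)$, regarded as a left module, and let $A=P^n/\operatorname{im}P^{n-1}$. By hypothesis $A$ has projective dimension at most $n$, and it contains the infinite cyclic group $H^n(\Gamma;\mathbb Z\Gamma)$.

The quotient of $A$ by this subgroup is countable and embeds in $P^{n+1}$. Countable subgroups of a product of copies of $\mathbb Z$ are free, so this quotient is free abelian. Twist $A$ by the character through which $\Gamma$ acts on $H^n(\Gamma;\mathbb Z\Gamma)$. We obtain an equivariant map $\mathbb Z\to A$ with an additive retraction $\varepsilon$, where $A$ is free abelian and has projective dimension at most $n$.

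Let $M=P_n/dP_{n+1}$. Then $M\otimes A$ is an $n$-th syzygy of $A$, so it is projective. Thus $M\to M\otimes A$ lifts to an equivariant map $M\to P_n\otimes A$. Its composite with $1\otimes\varepsilon$ is a section showing that $M$ is coarsely projective.

By Theorem 2.3, $M$ is projective. So $\Gamma$ has type $FP$ and dimension at most $n$. Its cohomology with coefficients in $\mathbb Z\Gamma$ is then a single copy of $\mathbb Z$ in degree $n$, which is the criterion for Poincaré duality. ∎

**Proposition 5.1.** *Let $Q$ be a group, and let $K$ be a bounded complex of finitely generated projective $\mathbb ZQ$-modules in nonnegative degrees. Suppose that $H_0(K)$ is the trivial module $\mathbb Z$ and that $H_*(K)$ is a finitely generated abelian group. Then $Q$ has type $FP_\infty$ and finite coarse dimension.*

*Proof.* Suppose that $Q$ has type $FP_k$, as it does for $k=0$. Then every module which is finitely generated over $\mathbb Z$ has type $FP_k$. In particular the modules $H_i(K)$ do.

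Let $Z_i$ and $B_i$ be the cycles and boundaries of $K$. If $B_i$ has type $FP_k$, then so does $Z_i$, and hence so does $B_{i-1}=K_i/Z_i$. By descending induction $B_0$ has type $FP_k$. Therefore $\mathbb Z=K_0/B_0$ has type $FP_{k+1}$. This proves the first assertion.

Let $K^\vee=\operatorname{Hom}_{\mathbb Z}(K,\mathbb Z)$. Take a projective resolution of $K^\vee$ and truncate it in degree one, dividing out the boundaries there. This gives an equivariant quasi-isomorphism $V\to K^\vee$, with $V$ bounded and free over $\mathbb Z$. The complex $D=K\otimes V$ is bounded and projective.

Over $\mathbb Z$, the complex $K$ is homotopy equivalent to a finite free complex. So the natural map $D\to\operatorname{Hom}_{\mathbb Z}(K,K)$ is a quasi-isomorphism. The identity of $K$ defines a chain map $C_*\to\mathbb Z\to\operatorname{Hom}_{\mathbb Z}(K,K)$, and this lifts up to homotopy to an equivariant map $u:C_*\to D$.

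Choose $v\in K_0$ representing $1\in H_0(K)$. Evaluating on $v$ and projecting to $H_0(K)$ gives an additive chain map $\varepsilon:D\to\mathbb Z$, and $\varepsilon u$ is the augmentation. Apply Lemma 2.1(c). ∎

*Proof of Theorem 4.* Let $P_*$ be a finite projective resolution of $\mathbb Z$ over $\mathbb Z\Gamma$. Apply Proposition 5.1 to $K=\mathbb Z\otimes_NP_*$ and $Q=\Gamma/N$. Theorem 2 gives the first assertion.

The center $Z$ of $\Gamma$ is torsion free, and its rank $k$ is at most $\operatorname{cd}\Gamma$. Choose a subgroup $N\cong\mathbb Z^k$ of $Z$. By Proposition 5.1 and Lemma 4.1, the finite subgroups of $\Gamma/N$ have bounded order. The torsion abelian group $Z/N$ is therefore finite. Hence $Z$ is finitely generated. ∎

This completes the proofs of the theorems in the introduction. We end with a consequence for manifolds which need not be aspherical, for example those covered by $S^k\times\mathbb R^n$ with $k\ge2$.

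**Corollary 5.2.** *Let $X$ be a finite connected complex with torsion free fundamental group $\Gamma$, whose universal cover has finitely generated homology. Then $B\Gamma$ is finitely dominated. If $X$ is homotopy equivalent to a closed manifold, then $\Gamma$ is a Poincaré duality group.*

*Proof.* Apply Proposition 5.1 to the chains of $\tilde X$, and then Corollary 2.4. This gives the first assertion. Now $\tilde X\to X\to B\Gamma$ is a homotopy fibration of finitely dominated complexes. In such a fibration the total space satisfies Poincaré duality if and only if the base and the fiber do [Go]. ∎
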